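\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\st}[1]{\par\medskip\noindent\textbf{#1:}\ }
\newcommand{\qed}{\ $\blacksquare$\par\medskip}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{Exponential Mixing, Bohr Chaos and Universality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a $C^{1+\alpha}$ diffeomorphism of a closed manifold which is exponentially mixing for a smooth measure $\mu$. We prove that $f$ is Bohr chaotic and that an iterate $f^p$ is universal: every non-atomic ergodic system of entropy less than $h_\mu(f^p)$ is isomorphic to one of its invariant measures. The number $p$ depends only on how many Lyapunov exponents vanish. No iterate is needed if at most one vanishes, or if $f$ belongs to an exponentially mixing flow. No form of hyperbolicity is assumed.
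\end{abstract}

\section{Introduction and Main Results}

Following \cite{FFRS}, a topological dynamical system $(X,T)$ is \emph{Bohr chaotic} if for every bounded real sequence $(w_n)$ with $\limsup\frac1N\sum_{n<N}|w_n|>0$ there are $x\in X$ and $\varphi\in C(X)$ with $\limsup\frac1N|\sum_{n<N}w_n\varphi(T^nx)|>0$. An invertible system is \emph{$h$-universal} if every invertible ergodic system of entropy less than $h$, on a non-atomic standard probability space, is isomorphic to $(X,T,\nu)$ for some invariant measure $\nu$.

Tal \cite{Tal} tied Bohr chaos to the supply of invariant measures, and derived it from the specification property. Specification and its variants are also the main source of universality, in a line of work that runs from Krieger \cite{Kr} through Quas and Soo \cite{QS} to Burguet \cite{Bu} and Chandgotia and Meyerovitch \cite{CM}.

For a diffeomorphism with a hyperbolic measure of positive entropy, Katok's horseshoes \cite{Ka} give Bohr chaos, and universality up to a period (see \cite{FFRS,Bz}). Hou, Lin and Tian \cite{HLT} proved Bohr chaos for systems with a semi-horseshoe, which include the uniformly partially hyperbolic diffeomorphisms. For a general measure with zero exponents, however, Pesin theory yields only shadowing with jumps in the center direction \cite{LZ}. We obtain true orbits, and both properties, from a purely statistical hypothesis.

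Throughout, $f$ is a $C^{1+\alpha}$ diffeomorphism ($0<\alpha\le1$) of a closed Riemannian manifold $M$, and $\mu$ is an invariant probability measure with a positive continuous density. We assume \emph{exponential mixing}: for some $C,\gamma>0$,
\[
\Big|\int\varphi\cdot\psi\circ f^n\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\le Ce^{-\gamma n}\|\varphi\|_{\rm Lip}\|\psi\|_{\rm Lip}\qquad(n\ge0).
\]
Using $C^r$ norms gives the same notion. Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKR} proved that $(f,\mu)$ is then Bernoulli, and in particular $h_\mu(f)>0$. Our result concerns the other invariant measures of $f$.

\st{Theorem 1.1} Let $d_c$ be the number of zero Lyapunov exponents of $\mu$, and let $p$ be the least common multiple of $1,2,\dots,\binom{d_c}{\lfloor d_c/2\rfloor}$. Then $(M,f^p)$ is $h_\mu(f^p)$-universal, and $(M,f)$ is Bohr chaotic.

\st{Corollary 1.2} $(M,f)$ itself is $h_\mu(f)$-universal if $d_c\le1$, which always holds when $\dim M\le3$. The same is true, for any $d_c$, if $f$ is the time-$t$ map ($t\ne0$) of a $C^{1+\alpha}$ flow which is exponentially mixing for $\mu$.
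\medskip

For flows, apply the theorem to the time-$t/p$ map. We do not know whether $p=1$ suffices for every diffeomorphism.

In Section 2 we connect any two points with suitable statistics by a well-behaved pseudo-orbit of length $n$, with exponentially small jumps. This is the only place where the mixing rate is used. Its main lemma is a variant of the equidistribution of unstable leaves in \cite{DKR}.

In Section 3 we pass to true orbits. The difficulty is that the new orbits need not have zero center exponents, and a weakly expanding direction cannot be followed for long unless it is entered transversally. We therefore start from a measure with as many positive exponents as possible, so that no further ones can appear. A rank argument provides transversal connections, and is the source of $p$. This step is akin to quasi-multiplicativity of matrix products \cite{Fe}, and the repeated correction of center errors is akin to a blender \cite{BD}. The outcome is a specification property for a family of compact invariant sets (Theorem 3.7).

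In Section 4 we deduce Theorem 1.1. Bohr chaos follows by the parsing argument of \cite{Tal}. Universality follows by the familiar scheme of successive approximate embeddings (cf.\ \cite{QS,Bu,CM}). We give it in full, since here the invariant set changes at every step.

\section{Exponential Mixing and Connecting Orbits}

Let $d_u,d_c,d_s$ count the positive, zero and negative exponents of $\mu$, and let $\lambda>0$ be smaller than the modulus of every non-zero one. A \emph{frame} at $x$ is any splitting $T_xM=E^u\oplus E^c\oplus E^s$ with these dimensions. Embed $M$ in a Euclidean space and record a frame by its projections $\Pi^u,\Pi^c,\Pi^s$, extended by zero to the normal space. The framed points then form a closed subset $\hat M$ of a Euclidean space, with distance $\hat d$. We use the same letter for a framed point and its base point, and $d$ for the distance in $M$. The derivative induces a homeomorphism $\hat f$ of $\hat M$, and the Oseledets frames lift $\mu$ to a measure $\hat\mu$.

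\st{Conventions} We use a small parameter $\eps>0$. Constants in $O(\cdot)$ depend only on $(f,\mu)$. At a given large scale $m$ (later $n$), a quantity is \emph{negligible} if it is at most $e^{-cm}$, where $c>0$ depends only on $(f,\mu)$. Finitely many such constants occur, and $\eps$ is chosen after all of them. Thus a negligible quantity times $e^{O(\eps m)}$ is negligible. How large the scale must be may depend on all earlier choices.
\medskip

A \emph{path} of length $l$ is a sequence $x_0,\dots,x_l$ in $\hat M$. Its \emph{errors} are the numbers $\hat d(\hat fx_t,x_{t+1})$, and its \emph{jumps} are the numbers $d(fx_t,x_{t+1})$. Its \emph{cocycle} is
\[
A_t=\sum_{*=u,c,s}\Pi^*_{t+1}Df(x_t)\Pi^*_t ,
\]
and $A_{s,t}$ denotes the resulting map from time $s$ to time $t$. The path is \emph{$b$-tame} ($b\ge1$) if $l\le e^b$, the $A_t$ are invertible, and
\begin{gather*}
\|A_{s,t}\Pi^c_s\|\le e^b\quad\text{for all }s,t,\\
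\|A_{s,t}\Pi^s_s\|,\ \|A_{t,s}\Pi^u_t\|\le e^{b-\lambda(t-s)}\quad\text{for }s\le t.
\end{gather*}
For an $O(\eps m)$-tame path with negligible errors, $A_t$ is negligibly close to $Df(x_t)$. If two such paths are joined at negligibly close points, their tameness constants add, up to $O(1)$.

A sequence of invertible linear maps has an \emph{$(H;\beta,\beta')$-dichotomy}, where $\beta<\beta'$, if there are invariant projections $P_t$ with
\[
\|A_{s,t}(1-P_s)\|\le He^{\beta(t-s)},\qquad\|A_{t,s}P_t\|\le He^{-\beta'(t-s)}\qquad(s\le t).
\]
The next two lemmas are standard (cf.\ \cite{Co}), but we need their constants.

\st{Lemma 2.1} Let $(A_t)$ have an $(H;\beta,\beta')$-dichotomy with $H\ge1$ and $\beta,\beta'=O(1)$, and let $0<\kappa\le\min(1,(\beta'-\beta)/4)$. Let $\tilde A_t$ be invertible and $e_t=\|\tilde A_t-A_t\|$. If $H^2\kappa^{-1}\sup e_t$ is small enough, then $(\tilde A_t)$ has a $(2H;\beta+\kappa,\beta'-\kappa)$-dichotomy, and
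\[
\|\tilde P_t-P_t\|=O\Big(H^2\sum_se_se^{-(\beta'-\beta)|t-s|/2}\Big).
\]

\st{Proof} Rescale so that $\beta=-\beta'$, and extend both sequences to $\mathbb Z$ by the same maps, scalar on the range and kernel of $P$. The Green kernel $G(t,s)$, equal to $A_{s,t}(1-P_s)$ for $t\ge s$ and to $-A_{s,t}P_s$ for $t<s$, is bounded by $He^{-\beta'|t-s|}$. Since
\[
\sum_ie^{-\beta'|t-i-1|}e^{-(\beta'-\kappa)|i-s|}=O(\kappa^{-1})e^{-(\beta'-\kappa)|t-s|},
\]
the equation $\tilde G(t,s)=G(t,s)+\sum_iG(t,i+1)(\tilde A_i-A_i)\tilde G(i,s)$ has a solution bounded by $2He^{-(\beta'-\kappa)|t-s|}$. It inverts the perturbed difference operator on bounded sequences, so it is the Green kernel of a dichotomy. Taking $s=t$ gives the last estimate.\qed

Points near a path are written in exponential coordinates along it. We put $E^{cs}=E^c\oplus E^s$.

\st{Lemma 2.2} Let $x_0,\dots,x_l$ be a $b$-tame path with negligible errors, where $b=O(\eps m)$.

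(a) An orbit $(y_t)$ negligibly close to it can be framed as a $(b+O(1))$-tame $\hat f$-orbit, with
\[
\hat d(y_t,x_t)\le e^{O(b)}\max_se_s^\alpha e^{-\lambda|t-s|/2},
\]
where $e_s$ bounds both $d(y_s,x_s)$ and the error at time $s$. The Jacobians of the two cocycles along $E^u$ have ratio $1+o(1)$.

(b) A negligibly close pseudo-orbit with jumps at most $\rho$ is within $\rho e^{O(b)}$ of an orbit. If the path itself has jumps at most $\rho$, then for negligible $\zeta\in E^{cs}_0$ and $\xi\in E^u_l$ there is a unique negligibly close orbit with $\Pi^{cs}_0y_0=\zeta$ and $\Pi^u_ly_l=\xi$. It is within $e^{O(b)}(\rho+|\zeta|+|\xi|)$ of the path. It is $C^1$ in $(\zeta,\xi)$, with derivative negligibly close to that of $A_{0,t}\zeta+A_{l,t}\xi$.

(c) The difference $\Delta_t$ of two negligibly close orbits satisfies
\[
|\Pi^u_0\Delta_0|\le e^{O(b)-\lambda l}+(\text{negligible})\cdot|\Delta_0|.
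\]

\st{Proof} For (a), apply Lemma 2.1 with $\kappa=\min(\lambda/4,1/(l+1))$ to the projections $\Pi^u$ and $\Pi^u+\Pi^c$, after extending the cocycles to $\mathbb Z$ by $e^\lambda,1,e^{-\lambda}$. The resulting spaces are characterized by growth rates, so they are nested and define frames. The ratio of the one-step Jacobians differs from $1$ negligibly, and $l\le e^b$.

For (b), orbits solve $y_{t+1}=A_ty_t+N_t(y_t)$, where $|N_t(0)|$ is the jump and $DN_t$ is negligible. The Green operator has norm $e^{O(b)}$ on bounded sequences, so the contraction principle applies. A pseudo-orbit is an approximate fixed point of the same contraction.

For (c), write $\Delta_{t+1}=\tilde A_t\Delta_t$ by the mean value formula and apply Lemma 2.1.\qed

Put $\eta=\eps/100$. Fix $\delta>0$ with $100\delta<\lambda$ and $20\delta(\dim M+2)<\gamma$, and write
\[
r=e^{-\delta m/2},\qquad\rho=e^{-20\delta m}.
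\]
There are compact \emph{Pesin sets}, of measure arbitrarily close to $1$, with the following properties (\cite[Theorem 5.3.2]{BP}, \cite[Section 2.1]{DKR}). The Oseledets frame is H\"older on them, with an exponent that does not depend on the set. For all large $m$, the framed orbit of each of their points is $\eps m$-tame on $[-m,m]$.

Take Pesin sets $P\subset P'$ with $\mu(P)>1-\eta/4$. Call the points of $P'\cap f^{-m}P'$ \emph{good}. Call $x\in P$ an \emph{$m$-source} if good points fill at least $99\%$ of the box $\{\xi+\zeta:\xi\in E^u,\ \zeta\in E^{cs},\ |\xi|,|\zeta|\le r\}$ at $x$. These boxes are comparable to balls, with constants that depend only on $P$. By Fubini's theorem, the points of $P$ which are not sources have measure at most $C_P\,\mu(M\setminus P')$. We choose $P'$ so that for all large $m$ the $m$-sources have measure greater than $1-\eta/2$, and likewise for $f^{-1}$.

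\st{Lemma 2.3} Let $m$ be large and $x$ an $m$-source. Let $D$ be the graph at $x$ of a $C^1$ map $\phi:\{\xi\in E^u:|\xi|\le2r\}\to E^{cs}$, with $|\phi|/r$ and $\|D\phi\|$ negligible. Let $Z$ be the set of points within $2\rho$ of $D$ whose orbit stays $r^{1/3}$-close to that of a good point during $[0,m]$. Then the $\rho$-neighborhood of $f^mZ$ has measure greater than $0.9$.

\st{Proof} For $|\zeta|\le r$ let $D_\zeta$ be the graph of $\phi+\zeta$. We measure its subsets by the volume of their parameters $\xi$. By Fubini's theorem, on some $D_{\zeta_0}$ the good points with $|\xi|\le r$ form a set $\Gamma$ which has at least $98\%$ of the volume of the $r$-ball. We transfer this to an arbitrary $D_\zeta$.

Let $y\in\Gamma$, and let $J(y)$ be the Jacobian of $f^m$ along $E^u(y)$. In the frame of $y$, the disc $D_\zeta$ is a graph of negligible slope, at distance $O(r)$ from $y$. By Lemma 2.2(b) and a further contraction, the points $z\in D_\zeta$ that follow the orbit of $y$ are parametrized by
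\[
\pi_y(z)=\Pi^u_{f^my}(f^mz-f^my),\qquad|\pi_y(z)|\le3\sqrt r .
\]
By part (c), their parameters $\xi$ are within $o(r)$ of that of $y$, so the boundary of $D_\zeta$ plays no role. Their orbits stay $r^{1/3}$-close to that of $y$, and $f^mz-f^my=\pi_y(z)+o(\sqrt r)$. Frame $z$ by part (a). Then $T_zD_\zeta$ is negligibly close to $E^u(z)$, and by tameness its image is negligibly close to $E^u(f^mz)$. Hence $\pi_y$ has Jacobian $(1+o(1))J(y)$ on $D_\zeta$. If $v$ is the volume of the $d_u$-dimensional ball of radius $\sqrt r$, the set
\[
Z(y)=\{z\in D_\zeta:|\pi_y(z)|\le\sqrt r\}
\]
therefore has volume $(1+o(1))v/J(y)$.

Fix $z\in Z(y_0)$. Any $y\in\Gamma$ with $z\in Z(y)$ follows the orbit of $y_0$. So $J(y)=(1+o(1))J(y_0)$, and $\pi_{y_0}(y)$ is within $(1+o(1))\sqrt r$ of $\pi_{y_0}(z)$. By the previous paragraph applied to $D_{\zeta_0}$, these $y$ have volume at most $(1+o(1))v/J(y_0)$. Thus
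\[
\int_\Gamma\frac{1_{Z(y)}(z)}{\operatorname{vol}Z(y)}\,dy\le1+o(1).
\]
Integrating over $z\in\bigcup_yZ(y)$ shows that this union covers at least $97\%$ of the parameters $|\xi|\le r$.

Consequently $Z$ contains $96\%$ of the measure of the tube $\mathcal T=\{\xi+\phi(\xi)+\zeta:|\xi|\le r,\ |\zeta|\le\rho\}$. Take $\varphi\ge1_{\mathcal T}$ with $\int\varphi\,d\mu\le1.01\mu(\mathcal T)$ and $\|\varphi\|_{\rm Lip}\le C_P/\rho$, and let $\psi=(1-d(\cdot,f^mZ)/\rho)^+$. Exponential mixing gives
\[
0.96\,\mu(\mathcal T)\le1.01\,\mu(\mathcal T)\int\psi\,d\mu+C_P'\rho^{-2}e^{-\gamma m}.
\]
Since $\mu(\mathcal T)\ge\rho^{\dim M}$, the last term is $o(\mu(\mathcal T))$. So $\int\psi\,d\mu>0.9$.\qed

Fix a large $m_*$ and a relatively compact open neighborhood $U_0\subset\hat M$ of the framed set $P$, such that orbit segments of length $m_*$ starting in $U_0$ are $2\eps m_*$-tame. Then for all large $m$:
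\[
(*)\quad\begin{array}{l}\text{an $\hat f$-orbit segment of length $m$ with at most $2\eps m$}\\ \text{points outside $U_0$ is $O(\eps m)$-tame.}\end{array}
\]
Indeed, every subinterval splits into intervals of length $m_*$ starting in $U_0$ and at most $2\eps m+m_*$ single steps. Also, every time is within $2\eps m$ of a visit to $U_0$, which bounds the projections.

Let $n_0$ be so large that the above, and the inductive step in the next proof, hold at all scales $m\ge n_0$. Let $U\subset U_0$ be an open neighborhood of the framed points that are $n_0$-sources for both $f$ and $f^{-1}$. We take it so small that each of its points is within $e^{-\delta n_0}$ of such a source, in both distances. Note that $\hat\mu(U)>1-\eta$. At scale $n$, call $x\in\hat M$ a \emph{port} if its orbit has at most $2\eta n$ points outside $U$ in each of $[0,n]$ and $[-n,0]$.

\st{Theorem 2.4} There is $\delta_1>0$, depending only on $(f,\mu)$, such that for all large $n$ any two ports $x,x'$ are joined by an $O(\eps n)$-tame path of length $n$ with errors at most $e^{-\delta_1n}$.

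\st{Proof} By the maximal inequality, at most $2\eta n/\eps=n/50$ times are right endpoints of a subinterval of $[0,n]$ on which the orbit of $x$ is outside $U$ with frequency greater than $\eps$. Choose a time $t_*\in[0.3n,0.35n]$ that is not such an endpoint, and put $x_t=\hat f^{t_*+t}x$. In particular $x_0\in U$. Write
\[
\lfloor n/2\rfloor-t_*=m_0+\dots+m_J,\qquad m_0=n_0,\quad2m_i\le m_{i+1}\le10m_i,
\]
by doubling at every step but the last. Put $t_i=m_0+\dots+m_{i-1}$, so $t_i\le t_*$.

We construct $\hat f$-orbit segments $(y_t)_{|t|\le t_i}$ which are $O(\eps m_i)$-tame, start near $x_{-t_i}$ and end near an $m_i$-source. Here ``near'' means within $e^{-\delta m_i}$ in $M$ and within $e^{-\delta'm_i}$ in $\hat M$, for a constant $\delta'\le\delta$ fixed below. For $i=0$ take $x_0$.

Given the $i$-th segment, work at scale $m=m_i$. Prepend the points $x_t$ with $-t_{i+1}\le t<-t_i$. By $(*)$ and the choice of $t_*$, this adds $O(\eps m)$ to the tameness constant. Apply Lemma 2.2(b) with $\zeta=0$ and $|\xi|\le3r$. The endpoints of the resulting orbits contain a disc $D$ as in Lemma 2.3. By Lemma 2.2(c) on the first $m$ steps, these orbits start within $\rho$ of $x_{-t_{i+1}}$.

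For $z\in Z$, follow the orbit that ends at a point of $D$ within $2\rho$ of $z$, and then the orbit of $z$ for $m$ steps. This pseudo-orbit is negligibly close to the current path continued by the framed orbit of a good point. Correct it by Lemma 2.2(b) and frame it by Lemma 2.2(a). The new segment starts within $e^{-10\delta m}$ of $x_{-t_{i+1}}$. By Lemma 2.3, we can make it end within $e^{-10\delta m}$ of any chosen target in a subset of $P$ of measure greater than $0.8$. For $i<J$ we choose an $m_{i+1}$-source.

During its first and last $m$ steps, the new segment is $2r^{1/3}$-close to true $\hat f$-orbits. By Lemma 2.2(a), its end frames are within $e^{O(\eps m)}(r^{\alpha/3}+e^{-\lambda m/2})$ of theirs. With the H\"older continuity on $P'$, this gives distances at most $e^{-10\delta'm}$ in $\hat M$, for a $\delta'$ that depends only on $(f,\mu)$. The tameness constant has grown by $O(\eps m_i)$, and these increments sum geometrically. This completes the induction.

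Do the same for $x'$ and $f^{-1}$, using the remaining $\lceil n/2\rceil$ steps. The two sets of possible final targets intersect, so the two halves can be joined. Since $m_J\ge n/20$, all errors are negligible at scale $n$.\qed

\section{From Connecting Orbits to Specification}

Call an ergodic $\hat f$-invariant probability measure $\nu$ \emph{admissible} if $\nu(U)>1-\eta$. An example is $\hat\mu$. By $(*)$, an admissible measure has positive exponents on $E^u$ and negative ones on $E^s$. Let
\[
k=\text{the largest number of positive exponents of an admissible measure},
\]
and put $j=k-d_u$ and $R=\binom{d_c}{j}$. Each of $1,\dots,R$ divides $p$.

In this section the scale $n$ is a large multiple of $p$, and $a=\eps n$. Fix a port $o$. For each port $x$, Theorem 2.4 gives paths $B_x$ from $x$ to $o$ and $C_x$ from $o$ to $x$. For a path $Q$, let $[Q]$ be the map that its cocycle induces between the $R$-dimensional spaces $\bigwedge^jE^c$ at its ends. We write $CB$ for $B$ followed by $C$, so $[CB]=[C][B]$.

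\subsection{Transversal Connections}

Let $K$ be a large constant. In this subsection the implied constants do not depend on $K$, and $\rho$ takes a new meaning.

\st{Lemma 3.1} There are $1\le q\le R^2$, a negligible $\rho\ge e^{-\delta_1n}$ and loops $Q_1,\dots,Q_q$ at $o$ with the following properties. Put $b=K^qa$ and $\tau=(4q+2)n$. The loops are $b$-tame, have length $4qn$ and have errors at most $\rho$. Call a path \emph{allowable} if it is $2b$-tame with errors at most $\rho^{\alpha^2/4}$. If $x,x'$ are ports, $B:x\to o$ and $C:o\to x'$ are allowable of length $n$, and $Q:x\to x'$ is allowable of length $\tau$, then
\[
\Big\|[Q]-\sum_lc_l[CQ_lB]\Big\|\le e^{-Kb+O(b)}\quad\text{for some }|c_l|\le e^{O(b)}.
\]

\st{Proof} Let $\rho_1=e^{-\delta_1n}$ and $\rho_{i+1}=\rho_i^{\alpha^2/4}$. Say that $i$ is \emph{attained} if there are $i$ loops at $o$ of length $4in$, which are $K^ia$-tame with errors at most $\rho_i$, and whose matrices span a parallelepiped of $i$-dimensional volume at least $\exp(-K^ia\dim M)$. By Theorem 2.4, $1$ is attained, and clearly $R^2+1$ is not. Take $q$ attained with $q+1$ not attained, take the corresponding loops, and let $\rho=\rho_q$.

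Close up $Q$ and the paths $CQ_lB$ by $C_x$ and $B_{x'}$. We get $q+1$ loops of length $4(q+1)n$, which are $Kb$-tame with errors at most $\rho_{q+1}$. The matrices of the last $q$ span volume at least $e^{-O(b)}$, while all $q+1$ span volume less than $e^{-Kb}$. So the first is within $e^{-Kb+O(b)}$ of the span of the others, and Cramer's rule bounds the coefficients. Finally, multiply by $[B_{x'}]^{-1}$ and $[C_x]^{-1}$.\qed

A \emph{marked port} is a port with a projection of $E^c$ of rank $j$ and norm at most $e^a$. Write its $j$-th exterior power as $v_x\otimes v_x^*$, with $|v_x|=1$. For a path $Q$ between marked ports $x,x'$, put
\[
\sigma(Q)=|v^*_{x'}[Q]v_x| .
\]
This is a determinant. It measures how transversally $Q$ carries the range of the first projection to the kernel of the second. We say that $x$ is \emph{linked} to $x'$ if $\sigma(C_{x'}Q_lB_x)\ge e^{-Kb/2}$ for some $l$. We say that $x'$ is a \emph{successor} of $x$ if some allowable path $Q:x\to x'$ of length $\tau$ has $\sigma(Q)\ge e^{-b}$.

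\st{Lemma 3.2} A marked port is linked to each of its successors. If $x_i'$ is a successor of $x_i$ for $i=0,\dots,R$, then $x_i$ is linked to $x'_{i'}$ for some $i<i'$.

\st{Proof} By Lemma 3.1 there are indices $l(i)$ with $\sigma(C_{x_i'}Q_{l(i)}B_{x_i})\ge e^{-O(b)}$, which proves the first claim. Consider the $(R+1)\times(R+1)$ matrix with entries
\[
\big(v^*_{x'_{i'}}[C_{x'_{i'}}Q_{l(i')}]\big)\big([B_{x_i}]v_{x_i}\big).
\]
Its rank is at most $R$, its entries have modulus at most $e^{O(b)}$, and its diagonal entries have modulus at least $e^{-O(b)}$. Every non-trivial permutation uses an entry with $i<i'$. If all such entries were smaller than $e^{-Kb/2}$, the determinant would not vanish.\qed

\st{Lemma 3.3} Let $x$ be linked to $x'$, and let $y$ be a port with $\hat d(x,y)\le\rho^{\alpha/3}$. Let $B$ be the path $B_y$ with its first point replaced by $x$. Then $\sigma(C_{x'}Q_lB)\ge e^{-Kb}$ for some $l$.

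\st{Proof} The new error is at most $e^{O(a)}\rho^{\alpha^2/3}$, so $B$ is allowable. Use Lemma 3.1 to expand the path that witnesses the link in terms of the paths $C_{x'}Q_lB$.\qed

We now fix $K$, depending only on $(f,\mu)$. From here on $b$ and $Kb$ are $O(a)$.

\subsection{Gluing Orbit Segments}

Call a compact invariant set $Z\subset\hat M$ \emph{regular} if two conditions hold. First, all its ergodic measures are admissible. Second, along each of its orbits there is an invariant splitting $TM=F^+\oplus F^-$ with bounded projections, where $\dim F^+=k$ and $F^+$ is exponentially contracted in the past, with constants uniform on $Z$.

Fix a compact set $V\subset U$ and numbers $\eta'<\eta$ and $\chi>0$. A \emph{block} is an $\hat f$-orbit segment which, after being extended by $n$ steps at both ends, satisfies:
\begin{itemize}
\item among any $n$ consecutive points, at most $\eta'n$ lie outside $V$;
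\item $Df$ has an $(e^a;0,\chi)$-dichotomy of rank $k$, whose projections commute with those of the frame, with range $F^+\supset E^u$ and kernel $F^-\supset E^s$.
\end{itemize}
The points of a block are marked ports. If $x$ and $\hat f^\tau x$ lie on one block, then $\hat f^\tau x$ is a successor of $x$ by $(*)$. So is every marked port sufficiently close to it, markings included.

\st{Lemma 3.4} On a regular set the splitting $F^\pm$ is unique and continuous. There are $V,\eta',\chi$ such that, for every $K_2$ and all large $n$, all its orbit segments of length at most $K_2n$ are blocks.

\st{Proof} The pairs (point, splitting with the given constants) form a compact extension of $Z$. For each ergodic measure there, the $k$ exponents on $F^+$ are positive. By the maximality of $k$, those on $F^-$ are non-positive. The uniform growth rate of a continuous subadditive sequence on a compact system is the supremum of its rates over the ergodic measures \cite{Sc}. Hence $\|Df^m|F^-\|\le e^{o(m)}$ uniformly.

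It follows that $F^+$ consists of the vectors that decay exponentially in the past, and $F^-$ of those that grow subexponentially in the future. So the splitting is unique, hence continuous. It is preserved by the bounded equivariant maps $\Pi^*$.

By compactness, some continuous $0\le\varphi\le1$ supported in $U$ has integral greater than $1-\eta$ for all invariant measures on $Z$. Its long averages give $V$ and $\eta'$. Then $(*)$ shows that $E^u\subset F^+$ and $E^s\subset F^-$.\qed

\st{Lemma 3.5} Given $V,\eta',\chi$, there is an integer $K_1$ such that the following holds for every $K_2$ and all large $n$, with $T=K_1n\ge\tau$. Let $S_0,S_1,\dots$ be blocks with lengths in $[T,K_2n]$, the end of each linked to the start of the next. Then some forward $\hat f$-orbit follows them in turn at a negligible distance, spending $\tau$ steps between consecutive blocks. The closure of all the orbits so obtained is compact, and its eventual image is regular.

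\st{Proof} A \emph{chain} is a path made of the blocks in order, with consecutive blocks joined by an $O(a)$-tame path $Q$ that has negligible errors and $\sigma(Q)\ge e^{-O(a)}$. We cut a chain into \emph{stretches} at the midpoints of its blocks.

\emph{The cocycle of a chain.} Consider the stretch containing a joining path $Q$. Transport $F^+$ from the block before $Q$, and $F^-$ from the block after it, over the whole stretch. The bound on $\sigma(Q)$ says that these two spaces are complementary along $Q$, with projections of norm $e^{O(a)}$. At $s$ steps after $Q$, the first is a graph over the local $F^+$ with slope at most $e^{O(a)-\chi s}$. At $s$ steps before $Q$, the second is a graph over the local $F^-$ with the same bound.

So there is $C=O(1)$ such that, within a stretch, the second space grows by at most $e^{Ca}$ forwards and the first by at most $e^{Ca}$ backwards. Backwards across the whole stretch, the first is contracted by $e^{Ca-\chi T}$. At a midpoint, the splittings of the adjacent stretches differ by at most $e^{O(a)-\chi T/2}$. Changing the cocycle there by this amount makes the splitting invariant along the chain.

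On each stretch, of length $l$ say, multiply the maps by $e^{-(C+1)a/l}$. If $K_1$ is large, the rescaled cocycle has an $(e^{O(a)};-\beta,\beta)$-dichotomy of rank $k$. Here $\beta$ is $a$ divided by the upper bound on the length of a stretch, so $\beta\ge e^{-a}$. Its Green operator has norm $e^{O(a)}$, independently of $K_1$. We take $K_1$ so large that perturbations of size $e^{O(a)-\chi T/2}$ are small enough for Lemma 2.1 and for the contraction argument of Lemma 2.2(b).

\emph{The orbit.} Suppose that we have a chain ending with $S_i$, and an orbit within $\sqrt\rho$ of it, including the $n$ further steps of $S_i$. Let $x$ be the end of $S_i$. Apply Lemma 2.2(a) to the $2n$ steps around $x$. The corresponding point $y$ of the orbit becomes a port with $\hat d(x,y)\le\rho^{\alpha/3}$. Lemma 3.3 gives a joining path $C_{x'}Q_lB$ to the start $x'$ of $S_{i+1}$, which extends the chain.

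Follow the orbit up to $y$, then $C_{x'}Q_lB_y$, then the extended block $S_{i+1}$. This pseudo-orbit jumps only along the last joining path, and by at most $O(\rho)$. In particular, the distance from $y$ to $x$ is not among its jumps. Correct it by the contraction argument for the rescaled cocycle. That is, weight the correction at time $t$ by the reciprocal of the product of the scaling factors from $t$ on. This multiplies the jumps by $e^{O(a)}$ and does not increase Lipschitz constants. The correction is therefore at most $\rho e^{O(a)}e^{-sa}$ on the $s$-th stretch from the end. At any fixed time, all the corrections together sum to less than $\sqrt\rho$. So the induction continues, and the orbits converge.

\emph{Regularity.} The infinite chain consists of $O(a)$-tame pieces of length at least $n$. So $\Pi^u$ gives an $(e^{O(a)};O(\eps),\lambda-O(\eps))$-dichotomy, and symmetrically for $\Pi^s$. As in Lemma 2.2(a), now with $\kappa=\eps$, the limit orbit has invariant frames negligibly close to those of the chain. They are bounded by $e^{O(a)}$, which gives compactness. Lemma 2.1 for the rescaled cocycle gives the splitting $F^\pm$, and undoing the scaling only improves the backward contraction of $F^+$.

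For large $K_1$, the joining paths take up less than $(\eta-\eta')/2$ of the time. So on all long intervals, the orbit is outside a fixed compact neighborhood of $V$ in $U$ with frequency at most some $\eta''<\eta$. All these properties pass to the eventual image of the closure.\qed

\st{Lemma 3.6} For every $h<h_\mu(f)$ there is a regular set whose projection to $M$ has topological entropy greater than $h$.

\st{Proof} Let $\nu$ be admissible with $k$ positive exponents, all greater than some $\chi>0$. Choose $V$ and $\eta'$ with $\nu(V),\hat\mu(V)>1-\eta'$, and take $T=K_1n$ from Lemma 3.5. By the theorems of Birkhoff and Oseledets, for large $n$ a $\nu$-typical segment of length $(R+2)(T+\tau)$ is a block. It contains blocks $S_0,\dots,S_{R+1}$ of length $T$, separated by $\tau$ steps. By Lemma 3.2, with the indices in reverse order, the end of some $S_i$ is linked to the start of some $S_{i'}$ with $i'\le i$. We glue the periodic sequence $S_{i'},\dots,S_i,S_{i'},\dots$, and insert entropy into the joining paths.

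Fix $h<h'<h_\mu(f)$ and let $N=K_3n$, with $K_3$ a large constant. For large $n$, most $\hat\mu$-orbit segments of length $N$ are $a$-tame, begin and end at ports, and have at most $\eta'n$ points outside $V$ in any $n$ steps. By Katok's entropy formula \cite{Ka}, at least $e^{h'N}$ of them are pairwise $\eps_0$-separated, for some $\eps_0>0$ independent of $n$. Close them into loops at $o$ by Theorem 2.4. By the pigeonhole principle, a family $\mathcal H$ of at least $e^{h'N-O(n)}$ of these loops have matrices within $e^{-n}$ of the matrix $L$ of one of them.

Since $\|L^{\pm1}\|\le e^{O(a)}$, the Cayley--Hamilton theorem gives $I=\sum_{m=1}^Rc_mL^m$ with $|c_m|\le e^{O(a)}$. So whenever the proof of Lemma 3.5 selects a path $C_{x'}Q_lB$, there is $1\le m\le R$ such that
\[
\sigma(C_{x'}H_m\cdots H_1Q_lB)\ge e^{-O(a)}\quad\text{for all }H_1,\dots,H_m\in\mathcal H .
\]
These longer joining paths are still $O(a)$-tame, and outside $O(n)$ steps they visit $V$ with the required frequency. So the proof of Lemma 3.5 applies to them, with $K_1$ independent of $K_3$, and produces a regular set.

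Given a sequence in $\mathcal H^{\mathbb N}$, insert its terms in order. If two sequences first differ in the $i$-th term, that term is inserted at the same time in both constructions. It ends by time $i(N+T+O(n))$, and it separates the two orbits by $\eps_0/2$. The entropy is therefore at least $(h'N-O(n))/(N+T+O(n))$, which exceeds $h$ for large $K_3$.\qed

Let $g$ be a homeomorphism of a compact metric space. We say that a family $\mathcal X$ of compact invariant sets has \emph{specification} if for every $X\in\mathcal X$, every $0<\theta<1$ and all large $N$, there is $X'\in\mathcal X$ with the following property. Whenever orbit segments of $X$ of length at most $N$ are placed along $\mathbb Z$, with gaps of length between $\theta N$ and $N$, some orbit of $X'$ is within $\theta$ of all of them at the prescribed times.

\st{Theorem 3.7} The map $g=f^p$ has a family $\mathcal X$ with specification such that $\sup_{X\in\mathcal X}h_{\rm top}(X,g)\ge h_\mu(g)$.

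\st{Proof} Consider the compact $\hat f^p$-invariant subsets $X$ of regular sets which are the $\omega$-limit set, under $\hat f^p$, of one of their points. Let $\mathcal X$ consist of their projections to $M$. Supports of ergodic measures are of this type, so Lemma 3.6 and the variational principle give the entropy bound.

Fix such an $X$, and take $T=K_1n$ from Lemmas 3.4 and 3.5. A \emph{route} alternately follows an orbit of the ambient regular set for at least $T$ steps, and passes in $\tau$ steps to a point to which it is linked. We claim that there is $C=O(1)$ such that any $x,x'\in X$ are joined by a route of any prescribed duration $G\ge CT$ divisible by $p$, which begins and ends by following an orbit.

\emph{Reaching the right orbit.} Put $z=\hat f^{-G}x'$. Cut a long orbit segment from near $x$ to near $z$ into pieces. This gives points $x=z_0,z_1,\dots,z_I=z$ of $X$, and multiples $T_i\in[T,3T]$ of $p$, such that $z_{i+1}$ is a successor of $e_i=\hat f^{T_i}z_i$. Put $i_0=0$. While $i_l<I$, let $i_{l+1}$ be the largest index such that $e_{i_l}$ is linked to $z_{i_{l+1}}$. Then $i_{l+1}>i_l$. If $i_R<I$, Lemma 3.2 gives $l<l'\le R$ with $e_{i_l}$ linked to $z_{i_{l'}+1}$, contradicting the choice of $i_{l+1}$. So we reach $z$ after at most $R$ links, at a time $ps\le4RT$ with $s$ an integer.

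\emph{Recovering the lost time.} Following the orbit of $z$ would bring us to $x'$ late by $ps$ steps. For any $t$, apply Lemma 3.2 to the points $\hat f^{t+ls}z$, $0\le l\le R$, and their successors $\hat f^{t+ls+\tau}z$. It gives a link inside $[t,t+Rs+\tau]$ that saves $is$ steps, for some $1\le i\le R$. Do this for $t=m(Rs+\tau+T)$, $m=1,\dots,Rp$. Some value $i$ occurs at least $p$ times, and $p/i$ of those links save exactly $ps$ steps. There is room for them when $C$ is large. This proves the claim.

Given $\theta$ and a large $N$, let $n$ be the largest multiple of $p$ with $CK_1n\le p\theta N$. Fill the gaps of a prescription by routes. The resulting blocks have length at most $K_2n$, with $K_2$ independent of $N$. Apply Lemma 3.5, starting further and further in the past. We get a single regular set $Z'$ that contains a $\theta$-shadowing point for every prescription.

It remains to arrange transitivity. The prescriptions form a compact shift-invariant set $\Omega\subset(X\sqcup\{*\})^{\mathbb Z}$, where $*$ marks the gaps. By concatenating a dense list of finite prescriptions, we find a point whose $\omega$-limit set is $\Omega$. The pairs (prescription, shadowing point) form a compact invariant subset of $\Omega\times Z'$. Take a closed invariant subset of it which is minimal among those that project onto $\Omega$. By minimality, it is the $\omega$-limit set of any of its points above the point just found. Its projection to $Z'$ gives $X'$.\qed

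\section{Specification for a Family implies Bohr Chaos and Universality}

Let $B_l(x,\eps_0)$ be the Bowen ball of length $l$, and $R_l(x,\eps_0)$ the first positive time at which $x$ returns to it. For an ergodic measure $\mu_0$, the theorems of Brin and Katok \cite{BK} and of Downarowicz and Weiss \cite{DW} state that, almost everywhere,
\[
\lim_{\eps_0\to0}\liminf_{l\to\infty}\frac{-\log\mu_0(B_l(x,\eps_0))}{l}=\lim_{\eps_0\to0}\liminf_{l\to\infty}\frac{\log R_l(x,\eps_0)}{l}=h(\mu_0).
\]

\subsection{Proof of Bohr Chaos}

\st{Theorem 4.1.1} $(M,f)$ is Bohr chaotic.

\st{Proof} Take $X\in\mathcal X$ carrying a $g$-ergodic measure of positive entropy. The average of its first $p$ images under $f$ is $f$-ergodic and has positive entropy. So there is $\eps_0>0$ such that, for all large multiples $L$ of $8p$, some $z\in X$ satisfies $R_{L/8}(f^{iL/8}z,\eps_0)>2L$ for $0\le i<16$. Here Bowen balls and returns refer to $f$.

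By Theorem 3.7, for large $L$ there is $G\le L/4$ with the following property. Every sequence made of the two segments of length $L$ that start at $z$ and $f^Lz$, placed with gaps $G$, is $\eps_0/5$-shadowed by an $f$-orbit. For $i=0,1$, let $\varphi_i$ be continuous, equal to $1$ on $B_L(f^{iL}z,\eps_0/4)$ and to $0$ outside $B_L(f^{iL}z,\eps_0/2)$.

Every window of length $L$ overlaps a prescribed segment in at least $3L/8$ places. So along a shadowing orbit, $\varphi_i$ can be non-zero only at the start of a copy of the $i$-th segment: any other position would produce an excluded return. Hence $\varphi_0-\varphi_1$ takes arbitrary prescribed values $\pm1$ at the multiples of $L+G$, and vanishes at all other times. Given $(w_n)$, choose a residue class modulo $L+G$ on which $|w_n|$ has positive upper mean. Prescribe the signs of $w_n$ on it, and shift the orbit accordingly.\qed

\subsection{Proof of Universality}

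With Theorem 3.7, the next result completes the proof of Theorem 1.1.

\st{Theorem 4.2.1} Let $g$ be a homeomorphism of a compact metric space $M$, with a family $\mathcal X$ that has specification. If some member of $\mathcal X$ has topological entropy greater than $h$, then $(M,g)$ is $h$-universal.

\st{Proof} Assume $\operatorname{diam}M\le1$. By Krieger's theorem \cite{Kr}, the system to be embedded is a shift $(Y,S,\nu)$, where $Y=A^{\mathbb Z}$ with $A$ finite. Let $\mathcal J$ be the set of ergodic invariant measures on $Y\times X$ that project to $\nu$, where $X$ ranges over the members of $\mathcal X$ of entropy greater than $h$. For a measure $\omega$ on $Y\times M$ put
\[
D(\omega)=\inf_{\phi:M\to A}\omega\{\phi(x)\ne y_0\},\qquad E(\omega)=\inf_{\psi:Y\to M}\int d(x,\psi(y))\,d\omega,
\]
where $\phi,\psi$ are Borel. Each is an infimum of integrals of continuous functions with values in $[0,1]$: use partitions of unity on $M$ for $D$, and locally constant $\psi$ for $E$. An invariant measure that projects to $\nu$ and has $D=E=0$ is the graph of an isomorphism.

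By Lemma 4.2.2, we can choose $\omega_i\in\mathcal J$ with $D(\omega_i),E(\omega_i)<2^{-i}$, and with $D(\omega_i)$ small enough to apply part (ii) with $\zeta=2^{-i}$. In passing to $\omega_{i+1}$, let $\mathcal F$ consist of the functions that witness these bounds for $\omega_1,\dots,\omega_i$. Any limit point $\omega$ then has $D(\omega),E(\omega)\le3\cdot2^{-i}$ for all $i$.\qed

\st{Lemma 4.2.2} (i) $\mathcal J$ contains measures with $D+E$ arbitrarily small.

(ii) For every $0<\zeta<1$ there is $\zeta'>0$ with the following property. Let $\omega\in\mathcal J$ have $D(\omega)<\zeta'$, and let $\mathcal F$ be a finite set of continuous functions $Y\times M\to[0,1]$. Then there are $\omega'\in\mathcal J$ with $D+E$ arbitrarily small and $|\int F\,d\omega'-\int F\,d\omega|<\zeta$ for all $F\in\mathcal F$.

\st{Proof} We prove (ii). Fix $h(\nu)<h_1<h_2<h$. Let $L$ be a multiple of $8$ within $8$ of $\zeta N/4$. Choose $\zeta'$ so that, for large $N$, there are at most $e^{(h_2-h_1)L/2}$ ways to select at most $2\zeta'N$ of $N$ positions and write letters in them. Let $\omega$ live on $Y\times X$, and choose disjoint compact sets $(C_e)_{e\in A}$ in $M$ with $\omega\{x\in C_{y_0}\}>1-\zeta'$. Below, $\theta$ is small and then $N$ is large.

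\emph{Towers.} By the two-height Rokhlin lemma, almost every orbit of $Y$ can be cut, measurably and equivariantly, into intervals of length $N-1$ or $N$. Divide each interval, in order, into a \emph{code part} of length $L$, a gap of length $\lceil\theta N\rceil$, a \emph{main part}, and another such gap.

Apply the ergodic theorem for $\omega$ to all subintervals of $[-N,N]$ of length at least $L$, and count words with given block frequencies. We obtain a set of \emph{typical} words such that:
\begin{itemize}
\item the interval containing $0$ carries a typical word with probability $1-o(1)$;
\item typical words have at most $e^{h_1L}$ prefixes of length $L$;
\item each typical word $w$ has an orbit segment $(x_t)$ of $X$, indexed by the main part, with $x_t\in C_{w_t}$ except at $2\zeta'N$ positions at most. For every $y$ carrying $w$ and every $F\in\mathcal F$, the average of $F(S^ty,x_t)$ is within $\zeta/4$ of $\int F\,d\omega$.
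\end{itemize}
The \emph{message} of $w$ consists of its length, its letters outside the main part, and its exceptional positions with their letters. For small $\theta$ there are at most $e^{h_2L}$ messages. To an atypical word we assign any one of these messages and any segment.

\emph{The code.} Let $\mu_0$ be an ergodic measure on $X$ with entropy greater than $h$. There is $\eps_0>0$, chosen before $\theta$, such that for large $L$ there is a set $W$ with $\mu_0(W)>1/2$ whose points satisfy, for $0\le i<8$,
\begin{gather*}
\mu_0(B_L(x,\eps_0))\le e^{-hL},\qquad\mu_0(B_{L/8}(g^{iL/8}x,\eps_0))\le e^{-hL/8},\\
R_{L/8}(g^{iL/8}x,\eps_0)>L .
\end{gather*}
For each message $\Delta$, choose $c(\Delta)\in W$ independently, according to $\mu_0(\cdot\,|W)$. To $y$ we attach a prescription. On each main part it is the segment chosen above, and on each code part it is the orbit of $c(\Delta)$, where $\Delta$ is the message of that interval.

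Let $x$ be any point that $\theta$-shadows this prescription, with $\theta<\eps_0/4$. A \emph{match} is a pair $(s,\Delta)$ with $-N\le s\le0$ and $g^sx\in B_L(c(\Delta),\eps_0/4)$. It is \emph{false} unless an interval with message $\Delta$ starts at $s$. Fix $y$ and $s$. We bound the probability that a false match occurs at $s$ for some shadowing point $x$. The window $[s,s+L)$ meets at most two prescribed segments and one gap.

Suppose first that $c(\Delta)$ is not used in the window, so that it is independent of what is prescribed there. The points that could match are covered by $C^{\theta N}$ sets of Bowen diameter less than $\eps_0$, where $C$ depends only on $M$ and $\eps_0$. So all such messages together contribute at most $2e^{h_2L}C^{\theta N}e^{-hL}$.

Now let $\Delta$ be one of the at most two remaining messages. At least $L/3$ consecutive times of the window lie in a single prescribed segment. If this segment is the code of $\Delta$, then a false match gives a return excluded by the definition of $W$. Otherwise the segment is independent of $c(\Delta)$, and it confines one of the eight parts of the orbit of $c(\Delta)$ to a set of Bowen diameter less than $\eps_0$. This has probability at most $2e^{-hL/8}$.

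For small $\theta$, the sum of these bounds over $s$ tends to $0$. By Fubini's theorem, we can fix a code for which false matches are possible only for a set of $y$ of measure $o(1)$.

\emph{The new measure.} Take $X'$ from the specification property. It shadows all concatenations of the segments in an $(N,\eps_1)$-separated subset of $X$, for any fixed $\eps_1$. So its entropy exceeds $h$ when $\theta$ is small and $N$ is large. Lift the joint law of $y$ and its prescription to an ergodic measure on the compact space of triples ($y$, prescription, shadowing point in $X'$). Let $\omega'\in\mathcal J$ be its projection to $Y\times X'$.

Outside the gaps, $y$ determines $x$ within $\theta$, so $E(\omega')\le4\theta$. When there is no false match, the last match reveals the position and the message of the interval containing $0$. If the word of that interval is typical, then $y_0$ is either recorded in the message or is the index of the set $C_e$ nearest to $x$. So $D(\omega')=o(1)$. Finally, the main parts of typical words occupy all but $\zeta/4+2\theta+o(1)$ of the time. This gives the estimate for $\mathcal F$.

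For (i), start from any $X\in\mathcal X$ of entropy greater than $h$. Omit the main part and the second gap, and let $L$ be the largest multiple of $8$ not exceeding $N-1-\lceil\theta N\rceil$. The message is now the whole word, and the rest of the proof is unchanged.\qed

\begin{thebibliography}{99}
\bibitem{BP} L. Barreira, Ya. Pesin, \emph{Nonuniform Hyperbolicity}, Cambridge University Press, 2007.
\bibitem{BD} C. Bonatti, L. J. D\'iaz, Persistent nonhyperbolic transitive diffeomorphisms, Ann. of Math. 143 (1996).
\bibitem{BK} M. Brin, A. Katok, On local entropy, Lecture Notes in Math. 1007, Springer, 1983.
\bibitem{Bu} D. Burguet, Topological and almost Borel universality for systems with the weak specification property, arXiv:1901.00666.
\bibitem{Bz} J. Buzzi, The almost Borel structure of diffeomorphisms with some hyperbolicity, arXiv:1403.2616.
\bibitem{CM} N. Chandgotia, T. Meyerovitch, Borel subsystems and ergodic universality for compact $\mathbb Z^d$-systems via specification and beyond, arXiv:1903.05716.
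\bibitem{Co} W. A. Coppel, \emph{Dichotomies in Stability Theory}, Lecture Notes in Math. 629, Springer, 1978.
\bibitem{DKR} D. Dolgopyat, A. Kanigowski, F. Rodriguez Hertz, Exponential mixing implies Bernoulli, Ann. of Math. 199 (2024); arXiv:2106.03147.
\bibitem{DW} T. Downarowicz, B. Weiss, Entropy theorems along times when $x$ visits a set, Illinois J. Math. 48 (2004), 59--69.
\bibitem{FFRS} A. Fan, S. Fan, V. Ryzhikov, W. Shen, Bohr chaoticity of topological dynamical systems, arXiv:2103.04745.
\bibitem{Fe} D.-J. Feng, Lyapunov exponents for products of matrices and multifractal analysis. Part II: General matrices, Israel J. Math. 170 (2009).
\bibitem{HLT} X. Hou, W. Lin, X. Tian, Bohr chaoticity, semi-horseshoes and full-entropy abundance, arXiv:2604.05713.
\bibitem{Ka} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, Publ. Math. IH\'ES 51 (1980).
\bibitem{Kr} W. Krieger, On entropy and generators of measure-preserving transformations, Trans. Amer. Math. Soc. 149 (1970).
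\bibitem{LZ} G. Liao, X. Zu, Quasi-shadowing property for nonuniformly partially hyperbolic systems, arXiv:2501.03071.
\bibitem{QS} A. Quas, T. Soo, Ergodic universality of some topological dynamical systems, arXiv:1208.3501.
\bibitem{Sc} S. J. Schreiber, On growth rates of subadditive functions for semiflows, J. Differential Equations 148 (1998).
\bibitem{Tal} M. Tal, Some remarks on the notion of Bohr chaos and invariant measures, arXiv preprint, 2021.
\end{thebibliography}
\end{document}
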